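# Quantization of a generic chaotic 3D billiard with smooth boundary: deviations from GOE statistics survive the semiclassical limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the family of smooth 3D billiards with cubic symmetry that Prosen quantized numerically in 1996. He found small deviations from GOE statistics, which decreased with energy. We prove that, for almost every shape in an explicit open set containing his, deviations remain at arbitrarily high energy in the fully symmetric class: (i) the fraction of level spacings below $s$ is at least $cs$, so there is no level repulsion, and (ii) the number variance is at least $cL^{1/9}$, instead of logarithmic. Both bounds concern the complete spectrum of the class. Nothing is assumed about the chaotic motion or the chaotic levels.

&nbsp;

The spectrum of a fully chaotic system is expected to follow the Gaussian orthogonal ensemble (GOE) [1]. For a mixed system, Berry and Robnik [2] and Seligman and Verbaarschot [3] proposed that the regular levels form an independent Poisson subsequence. This would remove level repulsion and add a linear term to the number variance. For chaotic 3D billiards the evidence is numerical and semiclassical [4–6]. Prosen [5] computed levels up to the 62,000th in a smooth billiard whose regular phase space fraction he estimated at $10^{-3}$. He attributed the deviations from GOE to localized states, and found their decrease consistent with GOE statistics in the limit.

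Rigorous results say much less about the complete spectrum of a mixed system. Invariant tori carry accurate quasimodes [7–10]. Shnirelman deduced near degeneracies from tori that differ from their time reverses [8]. This gives nothing for the tori used below, whose time reverses are their mirror images. Hassell [11] and Gomes and Hassell [12] compared velocities of eigenvalues and quasi-eigenvalues under a deformation in order to study eigenfunctions, and we borrow that idea. Poisson pair correlation is known for some integrable systems [13], and arbitrarily small gaps for generic rough planar domains [14]. We know of no earlier proof of either bound below for a billiard of this kind. The obstacle for the number variance is that the unknown levels might cancel the fluctuations of the regular ones.

&nbsp;

The billiards of [5] have the boundary
$$r_B(\vec n)=1+a(n_x^4+n_y^4+n_z^4)+b\,n_x^2n_y^2n_z^2,\qquad |\vec n|=1 .$$
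Let $k_1\le k_2\le\dots$ be the Dirichlet wavenumbers of the states invariant under the cubic group $O_h$. Unfold them by $e_n=e(k_n)$, where $e(k)=\mathrm{Vol}\,k^3/(288\pi^2)+\dots$ is the smooth Weyl polynomial. Only its leading term matters here. Let $W_\Lambda(s)$ be the fraction of levels $k_n\le\Lambda$ with $e_{n+1}-e_n\le s$, and put
$$\Sigma^2_\Lambda(L)=\frac1{e(\Lambda)}\int_0^{e(\Lambda)}\big(\#\{n:e<e_n\le e+L\}-L\big)^2\,de .$$
For the GOE, $W(s)=O(s^2)$ and $\Sigma^2(L)=O(\log L)$. Define
$$\mathcal U=\{(a,b):\ r_B>0,\quad 0<12(6a-b)<27+9a+b\}.$$
This open set contains Prosen's shape $(-1/5,-12/5)$.

**Theorem.** *For almost every $(a,b)\in\mathcal U$ there are $c>0$ and $L_0$ such that*
$$\limsup_{\Lambda\to\infty}W_\Lambda(s)\ge cs\quad(0<s\le1),\qquad \limsup_{\Lambda\to\infty}\Sigma^2_\Lambda(L)\ge cL^{1/9}\quad(L\in\mathbb N,\ L\ge L_0).$$
*The averages of $W_\Lambda$ and $\Sigma_\Lambda^2$ over any subset of $\mathcal U$ of positive measure satisfy the same bounds with $\liminf$ in place of $\limsup$.*

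&nbsp;

We begin with the classical dynamics. A dilation does not change the unfolded spectrum, so we divide $r_B$ by $1+a/3+b/27$ and use
$$r=1+A\Big(\sum n_i^4-\tfrac13\Big)+B\Big(n_x^2n_y^2n_z^2-\tfrac1{27}\Big),\qquad p=(A,B).$$
The eight *vertices* $(\pm1,\pm1,\pm1)/\sqrt3$ then lie on the boundary. Write $\partial_1,\partial_2$ for the derivatives in $p$ along $d_1=(-1,9)$ and $d_2=(1,6)$. We have
$$\partial_1r=-w,\qquad w=\sum n_i^4-9n_x^2n_y^2n_z^2\ge0 .$$
Since $\sum n_i^4\ge1/3$ and $n_x^2n_y^2n_z^2\le1/27$, the function $w$ vanishes only at the vertices.

Near a vertex put $n_i=\big(\sqrt{1-s^2}+\sqrt2\,s\cos(\varphi-2\pi i/3)\big)/\sqrt3$. Then $w=\frac{10}3s^2+O(s^3)$ and $r=1+u_2s^2+u_3s^3\cos3\varphi+u_4s^4+O(s^5)$, where
$$u_2=\tfrac43A-\tfrac29B,\qquad u_3=\tfrac{\sqrt2}{27}(18A+B),\qquad u_4=-\tfrac76A+\tfrac5{12}B .$$
Take coordinates $(y,x_3)\in\mathbb C\times\mathbb R$ with the diagonal as axis. The boundary cap is
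$$x_3=\zeta(y)=1-\tfrac\kappa2|y|^2+u_3\,\mathrm{Re}\,y^3+c_4|y|^4+O(|y|^5),$$
with $\kappa=1-2u_2$ and $c_4=u_4+\frac12u_2-2u_2^2-\frac18$. The inequalities defining $\mathcal U$ say that $0<\kappa<1$.

Let $T$ be reflection in this cap followed by $x\mapsto-x$. Its generating function is the chord length $\big(|y+y'|^2+(\zeta(y)+\zeta(y'))^2\big)^{1/2}$, which to fourth order equals
$$2+\tfrac14|y+y'|^2-\tfrac\kappa2(|y|^2+|y'|^2)+u_3\mathrm{Re}(y^3+y'^3)+c_4(|y|^4+|y'|^4)+\tfrac\kappa{16}|y+y'|^2(|y|^2+|y'|^2)-\tfrac1{64}|y+y'|^4 .$$
The linearized orbits are $y_j=z_+e^{ij\beta}+z_-e^{-ij\beta}$ with $\cos\beta=2\kappa-1$. Their actions are $I_\pm=\frac12|z_\pm|^2\sin\beta$. Put $N=I_++I_-$ and $M=I_+-I_-$.

The two frequencies coincide. However, if $e^{ij\beta}\ne1$ for $1\le j\le5$, threefold symmetry excludes all angle-dependent resonant terms of degree below six. So the Birkhoff normal form is $2+\beta N+H_4(I)+O(|z|^6)$.

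To compute $H_4$, put $X=|z_+|^4+|z_-|^4$ and $Y=|z_+z_-|^2$. The quartic terms average to $(2c_4+\kappa^2/4)X+(8c_4+\kappa^2\cos\beta)Y$. The cubic terms couple a correction $\delta y$ to the orbit through $6u_3\mathrm{Re}(y^2\delta y)$. Making the mean length stationary in $\delta y$, a harmonic of $y^2$ with amplitude $F$ and frequency $\omega$ contributes $-18u_3^2|F|^2/(\cos\omega-\cos\beta)$. The harmonics $\pm2\beta$ have total $|F|^2=X$, and the harmonic $0$ has $|F|^2=4Y$. Hence
$$H_4=\alpha_1X+\alpha_2Y=\frac{(2\alpha_1+\alpha_2)N^2+(2\alpha_1-\alpha_2)M^2}{\sin^2\beta},$$
$$\alpha_1=2c_4+\frac{\kappa^2}4+\frac{9u_3^2}{(1-\kappa)(4\kappa-1)},\qquad \alpha_2=8c_4+\kappa^2(2\kappa-1)-\frac{36u_3^2}{1-\kappa}.$$
Also $\partial_1\beta<0$, $\partial_2\beta=0$, and
$$\partial_2(2\alpha_1-\alpha_2)=-\frac{16}3+\frac{32\sqrt2\,u_3(8\kappa-1)}{(1-\kappa)(4\kappa-1)} .\tag{1}$$

Call $p$ *nondegenerate* if $e^{ij\beta}\neq1$ for $1\le j\le5$, if $2\alpha_1\pm\alpha_2\ne0$, and if (1) is nonzero. For Prosen's shape,
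$$\kappa=\tfrac7{19},\quad \cos\beta=-\tfrac5{19},\quad u_3=-\tfrac{5\sqrt2}{19},\quad c_4=-\tfrac{3103}{2888},\quad \alpha_1=\tfrac{2222}{1083},\quad \alpha_2=-\tfrac{113352}{6859},$$
and both terms of (1) are negative. This shape is therefore nondegenerate. The conditions are algebraic, so almost every point of $\mathcal U$ is nondegenerate.

Fix a nondegenerate $p_0$ and a small $\rho>0$, and put $\varepsilon=\rho^{1/4}$. Constants $c,C$ depend only on $p_0$ unless a subscript shows otherwise. A reflection at $x$, with outer normal $\nu$ and angle of incidence $\phi$, is given the weight $\sigma=2(x\cdot\nu)\cos\phi$. Differentiating $x\cdot\dot x$ shows that the weights along an orbit add up to its length, up to $O(1)$.

**Lemma 1.** *There are smooth symplectic coordinates $(\theta,I)$, respecting the threefold rotation, and a compact set $E$ in the interior of the triangle $\{0\le I_-\le I_+,\ N\le\rho\}$, with the following properties.*

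*(i) The complement of $E$ in the triangle has area $O(\varepsilon\rho^2)$.*

*(ii) $T$ has a generating function $\theta\cdot I+S(\theta,I)$, where $S-\Gamma(I)$ vanishes to infinite order for $I\in E$. The vectors $\nabla\Gamma(I)$, $I\in E$, are uniformly Diophantine.*

*(iii) Let $\langle\cdot\rangle$ be the average over the torus $I\in E$, and put $\ell=\langle\sigma\rangle$, $v_i=-\langle\sigma\,\partial_i\log r\rangle/\ell$. These functions extend smoothly, with $v_1=c_1N+O(\varepsilon\rho)$, $\nabla v_1=c_1\nabla N+O(\varepsilon)$ and $c_1>0$. Near $E$, the vector $v=(v_1,v_2)$ satisfies $|v(I)-v(I')|\ge c_\rho|I-I'|$.*

In particular, Prosen's billiard is not ergodic, as his simulations indicated.

*Proof.* We use the smooth KAM theorem for maps [15, 10]. Suppose that an exact symplectic map differs from an integrable map with nondegenerate twist by an analytic generating function of size $\delta$, on a complex neighbourhood of width $\varepsilon$ in the actions and $1$ in the angles. If $\delta/\varepsilon^2$ is small, there is a smooth symplectic change of variables, $O(\delta/\varepsilon^3)$-close to the identity in $C^1$, with this property: outside a set of actions of measure $O(\varepsilon)$, the coordinate tori are invariant, with uniformly Diophantine rotation.

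Rescale the Birkhoff actions by $\rho$ and let $q=\lceil1/\rho\rceil$. Then $T^q$ is $O(\rho)$-close to the integrable map generated by $q\beta N+q\rho H_4$. Apply the theorem with $\delta=C\rho$, on the quotient by the threefold rotation, in the region where the rescaled actions exceed $\varepsilon$. The change of variables is $O(\varepsilon)$ in $C^1$. Cut off its generating function near the edge of the region. Keep only the tori with rescaled $M\ge C_0\varepsilon$, and replace $E$ by the support of Lebesgue measure on it. This gives (i). A smooth function vanishing on $E$ now vanishes there to infinite order.

The image under $T$ of one of these tori is a Lagrangian graph with the same actions, so it meets the torus. Both are minimal sets of $T^q$, so they coincide. Thus $\partial_\theta S=0$ on $E$, and we take $\Gamma=\langle S\rangle$. Since $q\nabla\Gamma$ is Diophantine, (ii) follows.

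The variation of the chord length under $\partial_i$ is $\sigma\,\partial_i\log r$, up to a coboundary $g\circ T-g$. The Birkhoff transformation depends smoothly on $p$. So this variation also equals $N\partial_i\beta+\partial_iH_4+O(|z|^6)$, up to a coboundary. Coboundaries average to zero on invariant tori, and $\ell=2+O(\rho)$. In the rescaled actions we obtain
$$(v_1/\rho,\ v_2/\rho^2)=(c_1N,\ c_2N^2+c_3M^2)+O(\varepsilon)\quad\text{in }C^1 ,$$
with $c_1>0$, and $c_3\ne0$ by (1). On $M\ge C_0\varepsilon$ the main term expands distances by at least $cC_0\varepsilon$. Taking $C_0$ large proves (iii). ∎

For almost every orbit, let $\bar v$ be the long-time sum of $\sigma w/r$ per unit length. On the tori, $\bar v=v_1$. The next lemma says that nearly all orbits with small $\bar v$ lie on the tori.

**Lemma 2.** *Let $\vartheta=c_0\rho$ with $c_0$ small. Let $\mathcal S$ be the set of orbits with $\bar v<2\vartheta$ that lie neither on the tori of Lemma 1 nor on their images under $O_h$. Its Liouville measure is $O(\varepsilon\rho^2)$.*

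*Proof.* Let $d\lambda=\cos\phi\,d\omega\,dS$ be the invariant measure of the billiard map. The Liouville measure of $\mathcal S$ is $\int_{\mathcal S}\sigma\,d\lambda$, and $\int_{\mathcal S}(\sigma w/r)\,d\lambda\le2\vartheta\int_{\mathcal S}\sigma\,d\lambda$. Call a reflection of weight $\sigma$ *good* if the sum of $\sigma w/r$ over it and the next two reflections is at least $12\vartheta\sigma$. By invariance, good reflections carry at most half of $\int_{\mathcal S}\sigma\,d\lambda$. It remains to bound the others.

Fix a small $\delta_0$ and successively large constants $C_1,\dots,C_4$. A reflection farther than $C_1\sqrt\vartheta$ from all vertices is good. Among the rest, those with $\cos\phi\le C_2\sqrt\vartheta$ have total weight $O(\vartheta^{5/2})$. For any other, at a point $x$, consider the next point $x'$.

(a) Suppose $x'$ is within $\delta_0$ of the same vertex. The cap is strictly convex, so $|x-x'|\asymp\cos\phi\asymp\cos\phi'$, and the reflection is good.

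(b) Suppose $x'$ is within $\delta_0$ of another vertex. Then $\cos\phi'\ge1/2$, so the reflection is good unless $x'$ is within $C_3\sqrt\vartheta$ of that vertex. If the vertex is the antipode, the reflection lies in $\{N\le C\vartheta\}\subset\{N\le\rho/2\}$, where $\mathcal S$ has measure $O(\varepsilon\rho^2)$ by Lemma 1(i). Otherwise the chord is close to an edge or a face diagonal of the cube. At the vertex $(1,1,1)/\sqrt3$, the directions $(1,0,0)$ and $(1,1,0)$ are reflected into multiples of $(1,-2,-2)$ and $(-1,-1,-4)$. Neither is tangent or points to a vertex. So the following point is at least $\delta_0$ from all vertices.

(c) In the remaining cases, one of the next two chords starts within $O(\sqrt\vartheta)$ of a vertex and lands at least $\delta_0$ from all vertices. The reflection is good unless $\cos\phi\le C_4\vartheta$ at the landing. At each landing point, the exceptional directions fill finitely many strips of size $O(\vartheta)\times O(\sqrt\vartheta)$. Their $\lambda$-measure is therefore $O(\vartheta^{5/2})$.

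Finally, $\vartheta^{5/2}=O(\varepsilon\rho^2)$. ∎

&nbsp;

We next quantize the tori. Fix a large $R$, let $K=\Lambda/4\to\infty$, and vary the shape on the scale of a wavelength:
$$p=p_0+(\tau_1d_1+\tau_2d_2)/K,\qquad \tau\in Q=[-R,R]^2 .$$
Terms $o(1)$ and $O(K^{-j})$ refer to this limit with $\rho$ and $R$ fixed. By the min–max principle, the levels $k_n=O(K)$ are Lipschitz in $\tau$ with constant $C$. The following construction adapts that of [7–10] to the resonant orbit and the symmetry class. We use the standard calculus of semiclassical Fourier integral operators [16].

**Lemma 3.** *Let $m\in\mathbb Z^2$ with $m_+-m_-\in3\mathbb Z$, let $k\asymp K$, and suppose that $I=(m+(\frac12,\frac12))/k$ is within $2K^{-1/2}$ of $E$. There is a real phase*
$$\Phi_m(k,\tau)\sim k\Gamma(I)+\sum_{j\ge0}k^{-j}\Phi^{(j)}(I,k\tau/K),$$
*with smooth coefficients, such that*
$$\partial_k\Phi_m=\ell(I)+O(1/K),\qquad \nabla_\tau\Phi_m=-(k/K)\,\ell(I)v(I)+O(1/K).\tag{2}$$
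*The errors in (2) are also $O(1/K)$ after differentiation in $I$. If $\Phi_m\in2\pi\mathbb Z$, there is a normalized $O_h$-invariant function $u$, vanishing on the boundary, with $\|(\Delta+k^2)u\|=O(K^{-\infty})$. Along a solution curve $k(\tau)$, pulled back to a fixed domain, $\|\partial_\tau u\|=O(1)$ and the $\tau$-derivative of the error is $O(K^{-\infty})$.*

*Proof.* Put $h=1/k$. For $f$ microlocalized near the diagonal ray, the function
$$u_f(y,x_3)=\int e^{ik(y\cdot\xi+x_3\sqrt{1-|\xi|^2})}f(\xi)\,d\xi$$
solves the Helmholtz equation. It is $O(h^\infty)$ on the boundary outside the two caps. The restrictions $A_\pm f(y)=u_f(\pm(y,\zeta(y)))$ are elliptic Fourier integral operators, and $\mathcal M=-A_-^{-1}A_+$ quantizes $T$. Since $p-p_0=O(h)$, the parameter enters only the amplitude. It multiplies the principal symbol by $\exp\big(i(k/K)\sum_i\tau_i\,\sigma\,\partial_i\log r\big)$.

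Conjugate $\mathcal M$ by a quantization of the change of variables in Lemma 1 that commutes with the threefold rotation. Identify the circular oscillator state $m$ with $e_m=e^{im\cdot\theta}$. By Lemma 1(ii), for smooth $\psi(\theta)$,
$$\mathcal M(\psi e_m)=e^{ik\Gamma(I)}\big[a_0(\theta,I)\,\psi(\theta+\nabla\Gamma(I))+hD_1\psi+\dots\big]e_m+O(h^\infty).$$
Here $a_0\neq0$, and the $D_j$ are differential operators followed by the same shift.

The function $a_0$ has a logarithm on the torus. Indeed, contract the phase and amplitude of $\mathcal M$ to the origin, and the change of variables to its linear part. This deforms $\mathcal M$, through elliptic operators of the above form, into an operator diagonal in the $e_m$. The winding numbers of $a_0$ therefore vanish.

We solve $\mathcal M(\psi e_m)=e^{i\Phi_m}\psi e_m$ in powers of $h$, taking logarithms at leading order. Each step has the form $g(\theta+\nabla\Gamma)-g(\theta)=F(\theta)-\langle F\rangle$, and the constant $\langle F\rangle$ determines the next term of $\Phi_m$. Divide the $j$th Fourier coefficient by $e^{ij\cdot\nabla\Gamma}-1$, cutting off smoothly where this divisor is below half its Diophantine bound. The solution is smooth in $I$, and its error vanishes to infinite order on $E$. Borel summation gives $f$ with $\mathcal Mf=e^{i\Phi_m}f+O(h^\infty)$. Formula (2) follows from the factor in the principal symbol and from the action identity $\Gamma-I\cdot\nabla\Gamma=\ell$ on $E$.

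The wave $u_f(x)+e^{i\Phi_m}u_f(-x)$ is negligible on the upper half of the boundary. By Green's formula, its flux through $x_3=0$ is negligible. This flux is proportional to $(1-|e^{i\Phi_m}|^2)\int\sqrt{1-|\xi|^2}\,|f|^2$. So $\mathrm{Im}\,\Phi_m=O(h^\infty)$, and we discard it.

If $\Phi_m\in2\pi\mathbb Z$, sum $u_f$ over $O_h$. The threefold rotation fixes $f$, because $3$ divides $m_+-m_-$. The 16 distinct images have disjoint wave front sets, since $M>0$ on $E$. Hence the sum has norm comparable to that of $u_f$. Subtract an extension of its negligible boundary values, and normalize. Differentiation in $k$ or $\tau$ preserves the order of every operator used, which gives the last assertion. ∎

A *regular level* is a solution $k=\mu_\alpha(\tau)$ of $\Phi_m=2\pi j$, $\alpha=(m,j)$, for which $\mu_\alpha\in[K/2,3K]$ and $\mathrm{dist}(I,E)\le K^{-1/2}$ at $\tau=0$. By (2), its velocity is $(k/K)v(I)+O(1/K)$, and levels with the same $m$ are about $2\pi/\ell\approx\pi$ apart. Counting the lattice points $(m,j)$ gives the asymptotic density
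$$\frac{k^2\ell(I)}{6\pi}\,dk\,dI,\qquad I\in E.\tag{3}$$
The 16 images of the tori have phase volume $16(2\pi)^2\ell\,k^2\,dk\,dI$. So (3) is exactly their phase volume divided by $48(2\pi)^3$.

**Lemma 4.** *(a) Fix $\alpha$, $\eta>0$ and $0<x\le K$. Count the $\alpha'\ne\alpha$ with $|\mu_{\alpha'}-\mu_\alpha|\le xK^{-2}$ and $|v_1(I')-v_1(I)|\le\eta$. The mean of this count over $Q$ is at most $Cx(\rho\eta+C_\rho/R+o(1))$. Without the condition on $v_1$, it is at most $C_\rho x$ for every $x>0$.*

*(b) Outside a set of $\tau$ of measure $O(K^{-23})$, the regular levels are pairwise more than $K^{-30}$ apart. For every $\tau$, the $K^{-10}$-neighbourhood of an interval contains at least as many true levels as the interval contains regular levels.*

*Proof.* For $m'\ne m$ put $\Psi(\tau)=\Phi_{m'}(\mu_\alpha(\tau),\tau)$. By (2) and Lemma 1(iii), $\nabla\Psi$ has essentially constant direction on $Q$, and its size is comparable to $|v(I)-v(I')|\ge c_\rho|m-m'|/K$. Integrate along that direction. The fraction of $Q$ on which $\Psi$ is within $\delta$ of $2\pi\mathbb Z$ is at most
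$$C\delta\Big(1+\frac{C_\rho K}{R\,|m-m'|}\Big).\tag{4}$$
The condition on $v_1$ leaves at most $CK^2(\rho\eta+o(1))$ values of $m'$, and $\sum_{m'}|m-m'|^{-1}\le CK$. Taking $\delta=CxK^{-2}$ gives (a). For $x\ge cK^2$ the second bound follows from the spacing of the levels with fixed $m'$.

Summing (4) over the $O(K^6)$ pairs gives the first assertion of (b). For such $\tau$, each regular level has its own true level within $O(K^{-\infty})$. Every point of $Q$ is within $K^{-11}$ of such a $\tau$, and all levels are Lipschitz. ∎

&nbsp;

We can now treat the nearest neighbour spacings. The idea is that every true level must cross many regular levels as the shape changes.

**Proposition 1.** *For suitable $\rho$ and $R$ there is $c>0$ such that, for each $0<s\le1$ and all large $K$, the mean of $W_\Lambda(s)$ over $Q$ is at least $cs$.*

*Proof.* Here constants may depend on $\rho$ and $R$. Fix $\tau_2$ and regard $\tau_1\in[-R,R]$ as time. Consider the regular levels with $N\le\rho/3$ and those with $N\ge2\rho/3$. By Lemma 1, the velocities of these two families differ by a fixed multiple of $\rho$. Each family has at least $cK^2$ members in every interval of length $2\pi$ near $[K,2K]$.

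Take a true level $k_n$ starting in $[K,2K]$. Its mean velocity cannot match both families. So, for $R$ large, at least $cK^2$ regular levels pass from one side of $k_n$ to the other. For each of them choose a *meeting time*, at which $|\mu_\alpha-k_n|=2K^{-10}$. By Lemma 4(b), another true level is then within $3K^{-10}$ of $k_n$.

Put $\delta=sK^{-2}$, and let $n_K$ be the number of levels below $3K$ at $p_0$. Call $n$ *crowded* at a given time if $|k_j-k_n|<\delta|j-n|$ for some $j\le n_K$. Let $O_n$ be the relatively open set of such times. It contains all times within $c\delta$ of a meeting time.

Suppose that $O_n$ is not the whole interval. Take a component of length $l$ containing a meeting time, so that $l\ge c\delta$. At one of its endpoints $n$ is not crowded. At that endpoint, all regular levels that meet $k_n$ within the component lie within $Cl$ of $k_n$. By Lemma 4(b) and the definition of crowding, there are at most $Cl/\delta$ of them. Summing over components gives $cK^2\le C|O_n|/\delta$. So in all cases $|O_n|\ge cs$.

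If $n$ is crowded because of $j$, more than half of the gaps between $n$ and $j$ are below $2\delta$. Cover the crowded indices by such index intervals, with overlap at most two. The number of gaps below $2\delta$ is then at least one eighth of the number of crowded indices. Their unfolded size is at most $Cs$. Sum over the at least $cK^3$ admissible $n$, integrate over $Q$, and rescale $s$. ∎

&nbsp;

For the number variance we need information on the remaining levels. Fix $\tau$ for which the regular levels are separated as in Lemma 4(b), with corresponding shape $p$. Deform the shape further, on the scale of a level spacing, and put
$$y_n(t)=K\,k_n(p+tK^{-3}d_1)^2 .$$
For $k_n\asymp K$ these numbers have mean spacing of order one. The regular levels give lines $y_\alpha+t\dot y_\alpha$, with $y_\alpha=K\mu_\alpha^2$ and $\dot y_\alpha=2(\mu_\alpha/K)^2v_1(I)+O(1/K)$.

**Lemma 5.** *There are Hermitian matrices $H',V'$ of size $O(K^3)$ with*
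$$\mathrm{Tr}\,(\vartheta-V')_+\le C\varepsilon\rho^3K^3\tag{5}$$
*and the following property. For bounded $t$, and for $\varphi$ with bounded Lipschitz constant supported in $[K^3/2,5K^3]$,*
$$\sum_n\varphi(y_n(t))=\sum_\alpha\varphi(y_\alpha+t\dot y_\alpha)+\mathrm{Tr}\,\varphi(H'+tV')+o(K^3).$$

We will repeatedly use Lidskii's inequality [17] in the form $|\mathrm{Tr}\,\varphi(H_1)-\mathrm{Tr}\,\varphi(H_2)|\le\mathrm{Lip}(\varphi)\|H_1-H_2\|_1$.

*Proof.* Pull the problem back unitarily to the shape $p$, using an equivariant vector field $Z$ equal to $-(w/r)x$ near the boundary. As a quadratic form, the operator becomes $P+tK^{-3}P_1+O(K^{-6}P)$, where $P=-\Delta$ and $P_1$ has principal symbol $-2\xi\cdot(DZ)\xi$.

Let $\Pi$ project onto the symmetric states with $k_n\in[K/2,3K]$, and put $H=K\Pi P$ and $V=K^{-2}\Pi P_1\Pi$. Then $\|V\|\le C$. Eliminating the complementary subspace by a Schur complement shows that the relevant $y_n(t)$ are eigenvalues of $H+tV$, up to $O(K^{-3})$.

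Let $\psi_0$ be a Gaussian probability density, and put $V^\flat=\int\psi_0(s)e^{isP}Ve^{-isP}ds$. Integrating the derivative in $s$ gives $V-V^\flat=i[H,D]$ with $D$ Hermitian and $\|D\|=O(1/K)$. Conjugation by $e^{itD}$ therefore replaces $H+tV$ by $H+tV^\flat$, with norm error $O(1/K)$.

Project each quasimode $u_\alpha$ onto the wavenumbers within $K^{-30}/2$ of $\mu_\alpha$, and normalize. This changes it by $O(K^{-\infty})$ and gives orthonormal vectors $\phi_\alpha$. We may ignore the $O(K^2)$ levels near the ends of the range. Differentiating the quasimode equation along $d_1$ gives
$$(K^{-2}P_1-\dot y_\alpha)u_\alpha=-K^{-2}(P-\mu_\alpha^2)\,\partial_1u_\alpha+O(K^{-\infty}),\qquad \|\partial_1u_\alpha\|=O(K).$$
Apply $\Pi\hat\psi_0(P-\mu_\alpha^2)$. Since $x\hat\psi_0(x)$ is bounded, we get $\|(V^\flat-\dot y_\alpha)\phi_\alpha\|=O(1/K)$. Thus, up to trace norm $O(K^2)$,
$$H=\mathrm{diag}(y_\alpha)\oplus H',\qquad V^\flat=\mathrm{diag}(\dot y_\alpha)\oplus V'.$$
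This proves the formula for $\sum\varphi(y_n(t))$.

For (5), let $V_S$ be the average of $e^{is\sqrt P}Ve^{-is\sqrt P}$ over $0\le s\le S$, with $S$ fixed. Since $[P,V^\flat]=O(1)$, we have $[\sqrt P,V^\flat]=O(1/K)$, and so $(V_S)^\flat=V^\flat+O(S/K)$. Convexity and unitary invariance of $\mathrm{Tr}(\vartheta-\cdot)_+$ give
$$\mathrm{Tr}(\vartheta-V^\flat)_+\le\mathrm{Tr}(\vartheta-V_S)_++o(K^3).$$

We use two results of Zelditch and Zworski [18]. The first is the local Weyl law: for a pseudodifferential operator supported in the interior, the mean diagonal matrix element tends to the phase space mean of the symbol. The second is Egorov's theorem, for such operators microlocalized on rays that reflect transversally and end in the interior. Restriction to the symmetric class gives a factor $1/48$, since the other group elements have fixed sets of measure zero. Both results are uniform as $p\to p_0$, because the parametrices depend smoothly on $p$.

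For fixed $S$, the excluded rays and a thin boundary layer have arbitrarily small measure. So, for any $\delta>0$, $V_S$ is within Hilbert–Schmidt distance $\delta K^{3/2}$ of a compressed interior operator whose symbol approximates the time average of $-2\xi\cdot(DZ)\xi$ in $L^2$. Apply Jensen's inequality and the local Weyl law to that operator, and let $\delta\to0$.

Along a free flight, $-\dot x\cdot(DZ)\dot x=-\frac d{ds}(Z\cdot\dot x)$. At a reflection, $Z\cdot\dot x$ jumps by $\sigma w/r$. By Birkhoff's theorem the averaged symbol therefore tends in $L^1$ to $2|\xi|^2\bar v$ as $S\to\infty$. Hence
$$\mathrm{Tr}(\vartheta-V^\flat)_+\le\frac{K^3}{48(2\pi)^3}\int_{1/2\le|\xi|\le3}\big(\vartheta-2|\xi|^2\bar v\big)_+\,dx\,d\xi+o(K^3).$$
By (3), $\sum_\alpha(\vartheta-\dot y_\alpha)_+$ equals the contribution of the tori to the right side, up to $o(K^3)$. The remaining integrand is at most $\vartheta$ and is supported on $\mathcal S$. Lemma 2 now gives (5). ∎

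Estimate (5) says that almost all directions of the remaining matrix move faster than the slowest regular levels. A form of spectral averaging [19] then prevents the remaining levels from following the slow ones.

**Proposition 2.** *There is $c>0$ such that, for each large $L$, suitable $R$ and all large $K$, the mean of $\min(\Sigma^2_\Lambda(L),R)$ over $Q$ is at least $cL^{1/9}$.*

*Proof.* We will fix a large constant $C_*$ and then a small constant $c_*$. Choose $\rho$ so that
$$n:=\rho^2L=c_*/\varepsilon .$$
Then $n\asymp L^{1/9}$. Put $J=C_*n$, $\eta=\rho/J$ and $t_*=L/\eta$.

*The test function.* Call a regular level *slow* if $\mu_\alpha\in[K,2K]$ and $\dot y_\alpha\le\vartheta/2$. By (3) and Lemma 1, their number is comparable to $\rho^2K^3$. For $R$ large, Lemma 4(a) bounds the mean over $Q$ of
$$\sum_{\alpha'\ne\alpha,\ |\dot y_{\alpha'}-\dot y_\alpha|\le\eta}\big(1+|y_{\alpha'}-y_\alpha|/L\big)^{-2}\tag{6}$$
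by $CL\rho\eta=C/C_*$. By Markov's inequality, for at least half of the $\tau\in Q$ the regular levels are separated and at least half of the slow levels have (6) below $C/C_*$, with a larger $C$. Fix such a $\tau$, and call these slow levels the *test levels*.

Choose a nonzero real even Schwartz function $f$ with $\hat f$ supported in $\omega_0\le|\omega|\le2\omega_0$, where $\omega_0$ is a small constant. Put $g=f*f$, so that $g(0)>0$. Choose a Schwartz probability density $\chi$ with $\hat\chi$ supported in $[-\omega_0,\omega_0]$, and put $\chi_*(t)=\chi(t/t_*)/t_*$. Define
$$G(y,t)=\sum_{\alpha\ \mathrm{test}}f\Big(\frac{y-y_\alpha-t\dot y_\alpha}L\Big),\qquad (F,G)=K^{-3}\iint FG\,\chi_*(t)\,dy\,dt .$$
Let $F_{\rm reg}$ be the same sum over all regular levels, and let $F'=\mathrm{Tr}\,f((y-H'-tV')/L)$.

*The regular levels.* A pair of lines contributes
$$K^{-3}L\int\chi_*(t)\,g\big((\Delta y+t\Delta\dot y)/L\big)\,dt$$
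to $(F_{\rm reg},G)$. If $|\Delta\dot y|>\eta$, the Fourier supports in $t$ are disjoint and this vanishes. Otherwise the integral is $O((1+|\Delta y|/L)^{-2})$. For $C_*$ large, the bound on (6) makes the diagonal terms dominate. Thus
$$(F_{\rm reg},G)\ge cn,\qquad (G,G)\le Cn.\tag{7}$$

*The remaining levels.* Split the test velocities into $O(J)$ intervals of length $\eta$. By (6), test levels in one interval are at least $L$ apart at $t=0$. By time $t$ they have moved relative to each other by at most $L|t|/t_*$. So $|G|$, and the Lipschitz constant of
$$\varphi_t(y)=L\sum_{\alpha\ \mathrm{test}}g\Big(\frac{y-y_\alpha-t\dot y_\alpha}L\Big),$$
are both at most $CJ(1+|t|/t_*)$.

Choose a real Schwartz function $\psi$ with $\hat\psi=1$ near $0$ and $\hat\psi$ supported in $[-\omega_0,\omega_0]$. Put $\psi_*(t)=\psi(t/t_0)/t_0$ with $t_0=4L/\vartheta$. For $L$ large we have $\chi_*=\chi_**\psi_*$, and so
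$$(F',G)=K^{-3}\iint\chi_*(t')\psi_*(t)\,\mathrm{Tr}\,\varphi_{t'+t}(H'+t'V'+tV')\,dt\,dt' .$$
Replace $tV'$ by $t\widetilde V$, where $\widetilde V=V'+(\vartheta-V')_+\ge\vartheta$. We claim that the integral over $t$ then vanishes.

Indeed, by Fourier inversion of $g$, the trace is a superposition of functions
$$t\mapsto\mathrm{Tr}\exp\big(i\omega(H''+t(\widetilde V-\dot y_\alpha))/L\big),$$
with $H''$ Hermitian, $|\omega|\ge\omega_0$ and $\widetilde V-\dot y_\alpha\ge\vartheta/2$. Each is entire, of exponential type and bounded on the real axis. For $\omega>0$ it is bounded by a constant times $e^{-\omega\vartheta\,\mathrm{Im}\,t/(2L)}$ in the upper half plane. By the Paley–Wiener theorem its frequencies are at least $\omega_0\vartheta/(2L)$, which is outside the support of $\hat\psi_*$. The case $\omega<0$ is the complex conjugate. This proves the claim.

By Lidskii's inequality and (5), the replacement costs
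$$|(F',G)|\le CJ\,t_0\,\varepsilon\rho^3\le CJ\varepsilon n=CC_*c_*\,n .$$
Choose $c_*$ small. Together with (7), this gives $(F_{\rm reg}+F',G)\ge cn$.

*Return to the number variance.* The $L^1(dy)$ norm of $F_{\rm reg}+F'$ is $O(LK^3)$, uniformly in $t$. So we may restrict to $|t|\le t_L$, with $t_L$ independent of $K$ and $R$, at the cost of halving $c$. By Lemma 5 we may then replace $F_{\rm reg}+F'$ by $F=\sum_jf((y-y_j(t))/L)$. The tails of $\varphi_t$ outside $[K^3/2,5K^3]$ are negligible.

On this range $de/dy$ is bounded above and below, and it is constant up to $o(1)$ on bounded intervals. For $\omega_0$ small, the Fourier transform of the indicator of $[0,L]$ has no zeros on the support of the correspondingly rescaled $\hat f$. The rescaled $f$ is thus the convolution of this indicator with a rapidly decreasing kernel of mean zero and bounded $L^1$ norm. By Cauchy–Schwarz,
$$D(t):=K^{-3}\!\int FG\,dy\le C\,\Sigma_\Lambda(L)\Big(K^{-3}\!\int G^2dy\Big)^{1/2}+o(1),$$
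where $\Sigma_\Lambda$ is taken at the shape $p+tK^{-3}d_1$. Also $|D(t)|\le C_L$, because $G$ is bounded.

Take $R\ge C_L$ and put $\Xi=\min(\Sigma_\Lambda^2(L),R)$. Where $\Sigma^2_\Lambda>R$, we have $D\le\Xi$. Let $\bar\Xi=\int_{|t|\le t_L}\chi_*\Xi\,dt$. Using (7) again,
$$cn\le C(n\bar\Xi)^{1/2}+\bar\Xi+o(1),$$
so $\bar\Xi\ge cn$. Finally, average over $\tau$. The variable $t$ shifts $\tau$ by $O(K^{-2})$, which does not affect the limiting mean of a bounded function. ∎

**Proof of the Theorem.** Let $\Xi_\Lambda$ be $W_\Lambda(s)$ or $\min(\Sigma_\Lambda^2(L),R)$, with $R$ a fixed integer. Suppose that, for every $p_0$ in a bounded Borel set $\mathcal Y$, the lower limit of the mean of $\Xi_\Lambda$ over $Q$ is at least $x$. The corresponding boxes in parameter space shrink to points, so their convolutions with $1_{\mathcal Y}$ converge to $1_{\mathcal Y}$ in $L^1$. Since $\Xi_\Lambda$ is bounded, Fatou's lemma gives
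$$\liminf_{\Lambda\to\infty}\int_{\mathcal Y}\Xi_\Lambda\,dp\ge x|\mathcal Y| .$$
The same holds for every Borel subset of $\mathcal Y$. The reverse Fatou lemma then gives $\limsup\Xi_\Lambda\ge x$ almost everywhere on $\mathcal Y$.

By Propositions 1 and 2, the nondegenerate parameters are covered by countably many Borel sets on which $c$ and $L_0$ are fixed. For each rational $s$ or integer $L$, divide these sets further according to $R$, and apply the preceding paragraph. Monotonicity in $s$ covers real $s$. The averaged bounds follow because any set of positive measure meets one of the covering sets in positive measure. ∎

&nbsp;

To summarize, for almost every shape near the one computed in [5], neither the spacing distribution nor the number variance of the symmetric class converges to its GOE form. A limiting spacing law, if it exists, cannot show level repulsion of any order. This also excludes the Brody laws with positive exponent that were fitted in [5] at finite energy. The cause is a set of states localized along the body diagonals, whose density (3) is a fixed fraction of the total. There is no conflict with the conjecture of [1], since these billiards are not ergodic.

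Some questions remain open. The spectral bounds hold for almost every shape, and at the single point $(-1/5,-12/5)$ we have proved only the classical statements. The constants are small, and we do not claim that this mechanism dominates at the energies reached in [5]. Finally, the exponent $1/9$ is limited by the measure of the gaps between the tori, and the expected exponent is $1$ [3].
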